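\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\InR}{InRad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arcsinh}{arcsinh}
\DeclareMathOperator{\arccosh}{arccosh}
\newcommand{\sM}{\mathcal M}
\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\lsys}{\ell_{sys}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Inradius and systoles]{The Weil-Petersson inradius of moduli space and systoles beyond the Buser-Sarnak bound}
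\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the Weil-Petersson inradius of the moduli space $\sM_{g,n}$ uniformly in $g$ and $n$. If $n+1\geq g^{1/3}$, it equals $\sqrt{4\pi\ln(1+g/(n+1))}$ up to a universal additive error. For fixed $n$ and every large $g$, its square exceeds $\frac{8\pi}{3}\ln g$ by at least a constant multiple of $\ln g/\ln\ln g$.

To prove this we construct, in every large genus, a closed hyperbolic surface of systole at least $\frac43\ln g+c\ln g/\ln\ln g$. This disproves the upper bound $\frac43\ln g+O(1)$ conjectured by Schmutz Schaller.
\end{abstract}

\maketitle

\section{Introduction}

Let $S_{g,n}$ be a surface of genus $g$ with $n$ punctures, where $3g+n\geq4$. We equip its Teichm\"uller space $\Teich(S_{g,n})$ and its moduli space $\sM_{g,n}$ with the Weil-Petersson metric. The completion of $\sM_{g,n}$ is obtained by adding nodal surfaces \cite{Masur}. Writing $\partial$ for the set of nodal surfaces, the \emph{inradius} is
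\[\InR(\sM_{g,n})=\max_{X\in\sM_{g,n}}\dist_{wp}(X,\partial).\]

Wu \cite{Wu19} proved that the inradius has order $\sqrt{\ln g}$ when $n$ is fixed, and order $1$ when $g$ is fixed. His main tool was a Lipschitz bound for the square root of the systole $\lsys$. That bound was made explicit by Bridgeman-Bromberg \cite{BB} and by Wu \cite{Wu20}. Bridgeman-Bromberg also showed that $\InR(\sM_{g,0})$ is asymptotic to $\sqrt{2\pi\sys(g)}$, where $\sys(g)$ is the largest systole of a closed hyperbolic surface of genus $g$.

Comparing areas gives $\sys(g)\leq2\ln(4g-2)$. Buser-Sarnak \cite{BS} proved that $\sys(g)\geq\frac43\ln g-O(1)$ along a sparse sequence of genera; see also \cite{KSV,Mak}. Schmutz Schaller \cite{Sch} conjectured that $\sys(g)\leq\frac43\ln g+O(1)$; this formulation is \cite[Conjecture 1]{BM}. For all large genera, the lower bound for $\sys(g)/\ln g$ was raised to $\frac{19}{120}$ by Katz-Sabourau \cite{KS}, to $\frac29$ by Liu-Petri \cite{LP}, and recently to $1$ by Cai \cite{Cai}, in each case up to $o(1)$. So the best lower bounds for the inradius known to us are
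\[\liminf_{g\to\infty}\frac{\InR(\sM_{g,0})}{\sqrt{\ln g}}\geq\sqrt{2\pi},\qquad
\limsup_{g\to\infty}\frac{\InR(\sM_{g,0})}{\sqrt{\ln g}}\geq\sqrt{\frac{8\pi}3}.\]
When $n=[g^a]$ with $0<a<1$, Wu \cite{Wu19} found the order of magnitude $\sqrt{\ln g}$, using the surfaces of \cite{BMP}.

\medskip
\noindent\textbf{Notation.} The letter $C$ stands for a positive universal constant that may change from line to line. The constants implicit in $O(\cdot)$ and $\asymp$ are also universal. For $g\geq3$ we put
\[F(g)=\frac43\ln g+\frac{\ln g}{2000\ln\ln g}.\]
We have not tried to optimize the number $2000$.

\medskip
The main result of the paper is the following.

\begin{theorem}\label{main}
For all $g\geq3$ and $n\geq0$,
\[\InR(\sM_{g,n})\geq\sqrt{2\pi\min\Big\{F(g),\,2\ln\Big(1+\frac g{n+1}\Big)\Big\}}-C.\]
For all $g,n$ with $3g+n\geq4$,
\[\InR(\sM_{g,n})\leq\sqrt{4\pi\ln\Big(1+\frac g{n+1}\Big)}+C.\]
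\end{theorem}

\begin{corollary}\label{cor}
\textup{(1)} If $g$ is large and $n\leq g^{1/4}$, then
\[\InR(\sM_{g,n})^2\geq\frac{8\pi}3\ln g+\frac{\ln g}{400\ln\ln g}.\]
\textup{(2)} If $n+1\geq g^{1/3}$, then
\[\InR(\sM_{g,n})=\sqrt{4\pi\ln\Big(1+\frac g{n+1}\Big)}+O(1).\]
In particular $\InR(\sM_{g,[g^a]})=\sqrt{4\pi(1-a)\ln g}+O(1)$ for $\frac13\leq a\leq1$.
\end{corollary}

Behind the lower bound is a result on closed surfaces. To our knowledge it is new even along a subsequence of genera.

\begin{theorem}\label{systole}
For every sufficiently large $g$,
\[\sys(g)\geq\frac43\ln g+\frac{\ln g}{2000\ln\ln g}.\]
\end{theorem}

\begin{remark}
Theorem \ref{systole} contradicts Schmutz Schaller's conjecture, and hence also the proof of it announced in the preprint \cite{BM}. That argument cannot be correct: its Proposition 3.3, applied with $f(x)=0.9\ln x$, would exclude the Buser-Sarnak surfaces as well.
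\end{remark}

We also sharpen the asymptotic formula of Bridgeman-Bromberg to one with an exponentially small error.

\begin{theorem}\label{closed}
If $X$ is a closed hyperbolic surface with $L=\lsys(X)\geq1$, then
\[2\pi L-CL^2e^{-L/2}\leq\dist_{wp}(X,\partial)^2\leq2\pi L.\]
Consequently $\InR(\sM_{g,0})^2=2\pi\sys(g)+O(g^{-2/3})$.
\end{theorem}

This fails for surfaces with cusps (Remark \ref{cusprem}), because two punctures can collide more cheaply than the length of the curve around them suggests. Collisions are the source of the term $2\ln(1+g/(n+1))$ in Theorem \ref{main}.

The construction has two steps. First we enlarge the principal congruence group of level $N=mp_1\cdots p_k$ by allowing an independent sign modulo each prime $p_i$. This divides the genus by $2^k$. It also creates $2^k$ residue classes of traces, which in general could destroy the gain. We choose $m$ so that the least hyperbolic trace drops only by a factor of about $p_k^2$.

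Second, we show that the genera of surfaces with systole at least $L$ are closed under addition, and we express every large integer as a sum of available genera. The addition uses the slit gluing that Akrout-Muetzel \cite{AM} applied to Riemannian systolic ratios. Passing from curvature at most $-1$ to a hyperbolic metric is also a step in \cite{KS}, and our way of filling cusps is a quantitative version of that of Brooks \cite{Brooks}. On the Weil-Petersson side we follow \cite{Wol08,Wu19,BB} in estimating gradients of length functions.

For closed surfaces we do not determine the leading constant. Our results place all limit points of $\InR(\sM_{g,0})/\sqrt{\ln g}$ in $[\sqrt{8\pi/3},\sqrt{4\pi}]$, and they leave the following open.

\begin{question}
Does $\InR(\sM_{g,0})/\sqrt{\ln g}$ tend to $\sqrt{8\pi/3}$? Equivalently, does $\sys(g)/\ln g$ tend to $\frac43$?
\end{question}

\noindent\textbf{Plan of the paper.} Section \ref{s-pre} collects the background. Section \ref{s-dist} bounds the distance to the boundary from both sides. Section \ref{s-cong} constructs the congruence surfaces, and Section \ref{s-every} assembles them into surfaces of every large genus. Section \ref{s-proofs} completes the proofs of the results stated above.

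\section{Notations and preliminaries}\label{s-pre}

\subsection{Conformal metrics}
We write $\HH$ for the upper half plane and $\lambda_Y|dz|$ for the hyperbolic metric of a Riemann surface $Y$. We need the following form of the lemma of Ahlfors \cite{Ahl}.

\begin{lemma}\label{ahlfors}
Let $Y$ be a closed Riemann surface of genus at least $2$. Let $\lambda|dz|$ be a continuous conformal pseudometric on $Y$ such that $\Delta\ln\lambda\geq\lambda^2$ on $\{\lambda>0\}$ in the sense of distributions. Then $\lambda\leq\lambda_Y$.
\end{lemma}

\begin{proof}
The function $\ln(\lambda/\lambda_Y)$ is strictly subharmonic where it is positive. So it has no positive maximum.
\end{proof}

\begin{definition}
Let $X$ be a closed hyperbolic surface and $P\subset X$ a nonempty finite set. The pair $(X,P)$ is \emph{$L$-separated} if $\lsys(X)\geq L$ and any two distinct points of $P$ are at distance at least $L$.
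\end{definition}

\subsection{Weil-Petersson metric}
A cotangent vector at $X\in\Teich(S_{g,n})$ is a holomorphic quadratic differential $\varphi$ with at most simple poles at the punctures. Its squared norm is
\begin{equation}\label{conorm}
\int_X|\varphi|^2\lambda_X^{-2}\,dx\,dy.
\end{equation}
Our normalization is that of \cite{Wu19,BB}. The same definition applies to an orbifold $\HH/\Gamma$, where $\Gamma$ is a cocompact Fuchsian group, possibly with torsion. The tangent vectors there are the forms $\mu=y^2\overline\varphi$, with $\varphi$ a holomorphic $\Gamma$-invariant quadratic differential, and $\|\mu\|=\|\varphi\|$.

For a geodesic segment $\sigma\subset\HH$ parametrized by arc length, define
\[\Phi_\sigma(\mu)=\operatorname{Re}\int\varphi(\sigma(s))\,\sigma'(s)^2\,ds.\]
Put $K(r)=\frac3{4\pi}\cosh^{-4}(r/2)$. Then $\int_0^\infty K=\frac1\pi$.

\begin{lemma}\label{bergman}
Let $\Gamma$ be a cocompact Fuchsian group.

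\textup{(1)} If $A\in\Gamma$ is hyperbolic and $\sigma$ is a fundamental segment for $A$ on its axis, then the translation length of $A$ satisfies $d\ell_A=\Phi_\sigma$.

\textup{(2)} For every geodesic segment $\sigma$,
\[\|\Phi_\sigma\|^2\leq\iint\sum_{\gamma\in\Gamma}K\big(\dist_\HH(\sigma(s),\gamma\sigma(t))\big)\,ds\,dt.\]
\end{lemma}

\begin{proof}
(1) Normalize $A(z)=e^\ell z$. Gardiner's formula \cite{Gar} reads
\[d\ell_A(\mu)=\frac2\pi\operatorname{Re}\int_{1<|z|<e^\ell}\mu z^{-2}\,dx\,dy.\]
Expand $z^2\varphi=\sum_{j\in\ZZ}a_jz^{2\pi ij/\ell}$. In polar coordinates, both $d\ell_A(\mu)$ and $\Phi_\sigma(\mu)$ equal $\ell\operatorname{Re}a_0$.

(2) The reproducing kernel for quadratic differentials on $\HH/\Gamma$ is the Poincar\'e series of $\frac{12}\pi(z-\overline w)^{-4}$; see \cite{Kra}. So $\|\Phi_\sigma\|^2$ is the double integral of this series over $\sigma\times\sigma$, evaluated on the unit tangent vectors. It remains to note that
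\[\frac{12}\pi\,\frac{(\operatorname{Im}z)^2(\operatorname{Im}w)^2}{|z-\overline w|^4}=K(\dist_\HH(z,w)).\qedhere\]
\end{proof}

Since $K(r)\leq Ce^{-2r}$, we have the following tail bound. If a family of nonnegative numbers $d_\gamma$ has at most $Ce^r$ members in $[0,r]$ for every $r\geq0$, then
\begin{equation}\label{tail}
\sum_{d_\gamma\geq r}K(d_\gamma)\leq Ce^{-r}.
\end{equation}

For a simple closed geodesic $\alpha$, Riera's formula \cite{Riera} states that
\begin{equation}\label{riera}
\|\nabla\ell_\alpha\|^2=\frac2\pi\Big(\ell_\alpha+\sum_\eta\Big(u_\eta\ln\frac{u_\eta+1}{u_\eta-1}-2\Big)\Big).
\end{equation}
Here $\eta$ runs over the oriented geodesic arcs that meet $\alpha$ perpendicularly at both ends, and $u_\eta$ is the hyperbolic cosine of the length of $\eta$. Every term is positive.

\subsection{Augmented Teichm\"uller space}
We also write $\partial$ for the boundary of the completion of $\Teich(S_{g,n})$. The distance to $\partial$ is the same in Teichm\"uller space and in moduli space. Every $X\in\Teich(S_{g,n})$ is joined to every $Z\in\partial$ by a minimizing geodesic that lies in $\Teich(S_{g,n})$ except at $Z$ \cite{DW,Wol03}. Along it, the length of some essential simple closed curve tends to $0$. Here and below, essential means neither contractible nor peripheral.

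\begin{theorem}[Wolpert \cite{Wol08}]\label{wolpert}
Let $\alpha$ be an essential simple closed curve.

\textup{(1)} The function $\sqrt{\ell_\alpha}$ is convex along Weil-Petersson geodesics.

\textup{(2)} $\dist_{wp}(X,\partial)\leq\sqrt{2\pi\ell_\alpha(X)}$ for every $X$.
\end{theorem}

A second proof of (1) is in \cite{Wolf}.

\section{Distance to the boundary}\label{s-dist}

\subsection{Closed surfaces}
The next estimate holds for all closed geodesics, however long. Together with convexity, it lets us bound the distance to $\partial$ from information at a single point.

\begin{proposition}\label{grad}
Let $X$ be a closed hyperbolic surface with $L=\lsys(X)\geq1$. Every closed geodesic $\beta$ on $X$ satisfies
\[\|\nabla\ell_\beta\|^2\leq\frac{2\ell_\beta^2}{\pi L}\big(1+CLe^{-L/2}\big).\]
\end{proposition}

\begin{proof}
Write $X=\HH/\Gamma$, and let $\sigma:[0,L]\to\HH$ be a geodesic segment. Distinct points of a $\Gamma$-orbit are at distance at least $L$. By comparing areas, a ball of radius $r$ contains at most
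\[\frac{\cosh(r+L/2)-1}{\cosh(L/2)-1}\leq Ce^r\]
of them. An open ball of radius $L/2$ contains at most one. For $\gamma\neq1$ the triangle inequality gives $\dist_\HH(\sigma(s),\gamma\sigma(t))\geq L-|s-t|$. So by \eqref{tail},
\[\sum_{\gamma\in\Gamma}K\big(\dist_\HH(\sigma(s),\gamma\sigma(t))\big)\leq K(|s-t|)+K(L-|s-t|)+Ce^{-L/2}.\]
The integral of the first two terms over $[0,L]^2$ is
\[2\int_0^L(L-v)\big(K(v)+K(L-v)\big)\,dv=2L\int_0^LK\leq\frac{2L}\pi.\]
Lemma \ref{bergman}(2) now gives $\|\Phi_\sigma\|^2\leq\frac{2L}\pi(1+CLe^{-L/2})$.

Parametrize a lift of $\beta$ by $\mathbb R$, and let $\sigma_a$ be its restriction to $[a,a+L]$. By Lemma \ref{bergman}(1) and periodicity,
\[d\ell_\beta=\frac1L\int_0^{\ell_\beta}\Phi_{\sigma_a}\,da.\]
The claim follows from the triangle inequality.
\end{proof}

\begin{proof}[Proof of the inequalities in Theorem \ref{closed}]
The upper bound is Theorem \ref{wolpert}(2). For the lower bound, take $Z\in\partial$ at distance $d$ from $X$, and let $\beta$ be a curve pinched at $Z$. Along the geodesic from $X$ to $Z$, the function $\sqrt{\ell_\beta}$ is convex and tends to $0$. Hence $\sqrt{\ell_\beta(X)}\leq d\,\|\nabla\sqrt{\ell_\beta}(X)\|$. By Proposition \ref{grad},
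\[d^2\geq\frac{4\ell_\beta(X)^2}{\|\nabla\ell_\beta(X)\|^2}\geq\frac{2\pi L}{1+CLe^{-L/2}}\geq2\pi L-CL^2e^{-L/2}.\qedhere\]
\end{proof}

\subsection{A lower bound with punctures}

\begin{proposition}\label{lower}
Let $(\overline X,P)$ be an $L$-separated pair, and let $X=\overline X\setminus P$ carry its complete hyperbolic metric. Then
\[\dist_{wp}(X,\partial)\geq\sqrt{2\pi L}-C.\]
\end{proposition}

We first set up some notation. Fix $g\geq2$ and $n\geq1$. For $X\in\Teich(S_{g,n})$, let $\overline X$ be the closed surface obtained by filling in the set $P$ of punctures. Let $O=\HH/\Gamma$ be the hyperbolic orbifold on $\overline X$ with a cone point of angle $\pi$ at each point of $P$. The Schwarz lemma gives
\begin{equation}\label{three}
\lambda_{\overline X}\leq\lambda_O\leq\lambda_X.
\end{equation}
The Teichm\"uller space of $\Gamma$ is naturally $\Teich(S_{g,n})$ \cite{BG}, and the cotangent vectors are the same quadratic differentials. By \eqref{conorm} and \eqref{three}, the norm of a cotangent vector on $X$ is at most its norm on $O$. If it is pulled back from $\Teich(S_{g,0})$, its norm on $X$ is also at most its norm on $\overline X$.

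Let $D(X)$ be the least distance in $\HH$ between two distinct elliptic fixed points of $\Gamma$, and put
\[h(X)=\min\{\lsys(\overline X),D(X)\}.\]
The distance between the fixed points of two half-turns is half the translation length of their product. A quasiconformal map changes translation lengths by a factor of at most its dilatation \cite{Wol79}. Hence $h$ is locally Lipschitz.

The open balls of radius $r\leq D/2$ about the elliptic fixed points project to disjoint embedded cones in $O$. Each cone has area $\pi(\cosh r-1)$.

\begin{lemma}\label{hbasic}
\textup{(1)} If $(\overline X,P)$ is $L$-separated, then $h(X)\geq L$.

\textup{(2)} If $h(X)\geq6$, then $\lsys(X)\geq1$.
\end{lemma}

\begin{proof}
(1) The open balls of radius $L/2$ in $\overline X$ about the points of $P$ are disjoint embedded discs. Each component of their preimage under $\HH\to O$ contains exactly one elliptic fixed point. By \eqref{three}, a segment of length less than $L$ between two elliptic fixed points lies in this preimage. So its endpoints coincide.

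(2) Suppose that $\alpha\subset X$ is a simple closed geodesic of length less than $1$. By \eqref{three} it is contractible in $\overline X$. So it bounds a disc containing $j\geq2$ punctures. This disc has area $2\pi(j-1)$ in $X$, and no larger area in $O$.

The cones of radius $5/2$ are at mutual distance at least $1$, so $\alpha$ meets at most one of them. Thus the disc contains $j-1$ of these cones. Each has area greater than $2\pi$, which is a contradiction.
\end{proof}

\begin{lemma}\label{support}
If $h(X)\geq6$, there is a smooth function $f\geq h$ on $\Teich(S_{g,n})$ with $f(X)=h(X)$ and $\|\nabla f(X)\|^2\leq\frac2\pi h(X)+C$.
\end{lemma}

\begin{proof}
If $h(X)=\lsys(\overline X)$, let $f$ be the length on the filled surface of a systole of $\overline X$, and apply Proposition \ref{grad}.

Otherwise $h(X)=D<\lsys(\overline X)$. Let $\sigma:[-D/2,D/2]\to\HH$ be a segment joining two elliptic fixed points.

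We claim that its endpoints lie over different points of $P$. If not, $\sigma$ projects to a loop made of two radii of one closed cone of radius $D/2$. The radii are distinct, since the midpoint of $\sigma$ is not an elliptic fixed point. So the loop is simple. It is shorter than $\lsys(\overline X)$, and hence it bounds a disc. Let $j$ be the number of cone points in the interior of this disc. By Gauss-Bonnet, the disc has area less than $j\pi$. But it contains $j$ disjoint cones of radius $D/2\geq3$, each of area greater than $\pi$. This proves the claim.

Let $\Lambda<\Gamma$ be generated by the half-turns about the endpoints of $\sigma$. Let $f$ be half the translation length of their product. Then $f\geq h$ and $f(X)=D$. Lemma \ref{bergman}(1) and the invariance of $\varphi$ under the half-turns give $df=\Phi_\sigma$. We estimate the sum in Lemma \ref{bergman}(2).

The $\Lambda$-translates of $\sigma$ tile a geodesic line. So the elements of $\Lambda$ contribute $D\int_{-\infty}^\infty K(|r|)\,dr=\frac2\pi D$.

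If $\gamma\notin\Lambda$, the claim shows that $\sigma$ and $\gamma\sigma$ have no common endpoint. The point $\sigma(s)$ is within $D/2-|s|$ of an endpoint of $\sigma$. Therefore
\[\dist_\HH(\sigma(s),\gamma\sigma(t))\geq D-(D/2-|s|)-(D/2-|t|)=|s|+|t|.\]
Within distance $1$ of $\sigma(t)$ there is an open ball of radius $1/2$ that lies in the ball of radius $D/2$ about an endpoint of $\sigma$. Each point of $\HH$ lies in at most two $\Gamma$-translates of this small ball, counted with multiplicity. So at most $Ce^r$ elements $\gamma$ move $\sigma(t)$ into a given ball of radius $r$. By \eqref{tail}, the elements outside $\Lambda$ contribute at most $C\iint e^{-|s|-|t|}\,ds\,dt\leq C$.

Thus $df$ has squared norm at most $\frac2\pi D+C$ on $O$, and hence on $X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
We may assume that $L\geq6$. Let $X_t$ be a unit speed geodesic from $X$ to a point of $\partial$. By Lemma \ref{hbasic}, the function $h(X_t)$ starts at a value at least $L$ and eventually drops below $6$.

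It is locally Lipschitz in $t$. Suppose that it is differentiable at an interior time $t$ with $h(X_t)\geq6$. Then its derivative equals that of the function $f$ of Lemma \ref{support}, which touches it from above. So the derivative has absolute value at most $(\frac2\pi h+C)^{1/2}$. The geodesic therefore has length at least
\[\int_6^L\Big(\frac2\pi x+C\Big)^{-1/2}dx\geq\sqrt{2\pi L}-C.\qedhere\]
\end{proof}

\subsection{An upper bound with punctures}

\begin{lemma}\label{twocusps}
If an essential simple closed curve $\alpha$ bounds a twice-punctured disc, then
\[\dist_{wp}(X,\partial)\leq\sqrt{\pi\ell_\alpha(X)}+\sqrt{8\pi}.\]
\end{lemma}

\begin{proof}
Write $\ell=\ell_\alpha$. In the pair of pants bounded by $\alpha$, let $\eta$ be the simple perpendicular from $\alpha$ to itself that separates the two cusps, and let $d$ be its length. The seams and $\eta$ cut the pants into four quadrilaterals. Each has three right angles, an ideal vertex, and finite sides $\ell/4$ and $d/2$. Hence $\sinh(\ell/4)\sinh(d/2)=1$.

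For $u=\cosh d$ this gives $\frac{u+1}{u-1}=\cosh^2(\ell/4)$, and so
\[u\ln\frac{u+1}{u-1}-2\geq2\ln\cosh(\ell/4)-2\geq\frac\ell2-4.\]
Both orientations of $\eta$ occur in \eqref{riera}. Thus $\|\nabla\ell\|^2\geq\frac4\pi(\ell-4)$ throughout Teichm\"uller space.

Follow the negative gradient flow of $\ell$ at unit speed. While $\ell>4$, the quantity $\sqrt{\pi(\ell-4)}$ decreases at rate at least $1$. Within time $\sqrt{\pi\ell(X)}$ the flow line therefore converges to $\partial$ or reaches $\{\ell\leq4\}$. In the second case we apply Theorem \ref{wolpert}(2).
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
For $n=0$, combine Theorem \ref{wolpert}(2) with $\sys(g)\leq2\ln(4g-2)$.

Let $n\geq1$ and $X\in\sM_{g,n}$. Let $w$ be the largest number for which the open horoball neighborhoods of the cusps with boundary length $w$ are embedded and disjoint. Each has area $w$, so $w\leq2\pi(1+2g/n)$. By maximality there is a point of tangency $x$. The two rays from $x$ into the cusps form a simple ideal arc. Note that a horocyclic arc of length at most $w$ is homotopic, with fixed endpoints, to a geodesic arc of length at most $2\arcsinh(w/2)\leq2\ln(1+w)$.

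Suppose that the ideal arc joins two different cusps. The simple curve around it is homotopic to a product of the two horocycles through $x$. So its length is at most $4\ln(1+w)$. It is essential, since $(g,n)\neq(0,3)$. We apply Lemma \ref{twocusps}.

Suppose that the ideal arc joins a cusp to itself. A regular neighborhood of the arc and the cusp has two boundary curves, each homotopic to a horocyclic arc from $x$ to $x$. Neither is contractible, since each is homotopic to a geodesic loop. They are not both peripheral, since $(g,n)\neq(0,3)$. So there is an essential simple closed curve of length at most $2\ln(1+w)$. We apply Theorem \ref{wolpert}(2).

In both cases $\dist_{wp}(X,\partial)\leq\sqrt{4\pi\ln(1+w)}+\sqrt{8\pi}$. Since $1+w\leq C(1+g/(n+1))$, the proof is complete.
\end{proof}

\begin{remark}\label{cusprem}
Let $X_N$ be the quotient of $\HH$ by the principal congruence subgroup of level $N$ in $SL_2(\ZZ)$. Its systole is $4\ln N+o(1)$, and the proof above applies to it with $w=N$. Hence
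\[\limsup_{N\to\infty}\frac{\dist_{wp}(X_N,\partial)}{\sqrt{2\pi\lsys(X_N)}}\leq\frac1{\sqrt2}.\]
So \cite[Theorem 1.3]{BB}, which is stated for all surfaces of finite type, needs to be amended in the presence of cusps. We do not use that theorem.
\end{remark}

\section{Congruence surfaces with independent signs}\label{s-cong}

We start by showing that filling in large cusps changes lengths very little.

\begin{lemma}\label{fill}
Let $w$ be sufficiently large, and put $\kappa=1-2/\ln w$. Let $X$ be a hyperbolic surface of finite area and genus at least $2$. Suppose that its cusps have pairwise disjoint, embedded, closed horoball neighborhoods $B_i$ of boundary length $w$, and that all its closed geodesics have length at least $\ell_0$. Then the filled surface $\overline X$, with its hyperbolic metric, has $\lsys(\overline X)\geq\kappa\ell_0$. Moreover, distinct filled punctures $x_i,x_j$ satisfy
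\[\dist_{\overline X}(x_i,x_j)\geq2\ln w-4+\kappa\dist_X(B_i,B_j).\]
\end{lemma}

\begin{proof}
Put $a=2\pi/w$ and $\nu=\sqrt{1-a^2}$, and define $b$ by $\tanh(a+b)=a$. Write $B_i=\{y\geq1\}/(z\sim z+w)$. Define a metric $\lambda|dz|$ by
\[\lambda=\nu\lambda_X\ \text{ outside the }B_i,\qquad\lambda=\frac a{\sinh(ay+b)}\ \text{ on each }B_i.\]
The two expressions agree to first order at $y=1$. In the coordinate $\zeta=e^{iaz-b}$ the second is $2|d\zeta|/(1-|\zeta|^2)$. So $B_i\cup\{x_i\}$ becomes a hyperbolic disc centered at $x_i$. Its radius $R$ satisfies $2\pi\sinh R=\nu w$, whence $R\geq\ln w-2$.

The metric $\lambda$ is $C^1$ and piecewise smooth on $\overline X$, with curvature at most $-1$. By Lemma \ref{ahlfors} it suffices to prove both bounds for $\lambda$.

Take two points of $\partial B_i$ joined by a horocyclic arc of length $v\leq w/2$ in $X$. Let $d$ be the length of the corresponding geodesic arc of $X$ in $B_i$. Let $d'$ be the distance between the two points in the hyperbolic disc. Then
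\[\sinh\frac d2=\frac v2,\qquad\sinh\frac{d'}2=\frac{\nu w}{2\pi}\sin\frac{\pi v}w.\]
The ratio $r=\sinh(d'/2)/\sinh(d/2)$ lies in $[\frac12,1]$. If $v\leq\sqrt w$, then $r\geq1-C/w$, and concavity of $\arcsinh$ gives $d'\geq rd$. If $v\geq\sqrt w$, then $d\geq\ln w$ and $d'\geq d-2\ln2$. In both cases $d'\geq\kappa d$. We also have $\nu\geq\kappa$.

Given a path in general position, replace each passage through a disc by the geodesic arc of $X$ just described. This preserves the homotopy class in $\overline X$. The new path has length in $X$ at most $\kappa^{-1}$ times the old $\lambda$-length.

A loop that is not contractible in $\overline X$ becomes a loop of $X$ that is homotopic to a closed geodesic. This proves the first bound. A path from $x_i$ to $x_j$ consists of two end pieces of length at least $R$ and a path from $\partial B_i$ to $\partial B_j$. This proves the second.
\end{proof}

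Put $\theta(N)=\prod_{p\mid N}(1-p^{-2})$, which lies in $(\frac12,1]$. Let $\phi$ be Euler's function.

\begin{proposition}\label{block}
Let $p_1<\dots<p_k$ be odd primes, $Q=p_1\cdots p_k$ and $Q_i=Q/p_i$. Let $m\geq3$ be an integer with
\begin{equation}\label{cong}
mQ_i\equiv2\pmod{p_i^2}\qquad(1\leq i\leq k).
\end{equation}
Put $N=mQ$. If $N$ exceeds a universal constant, there is a pair $(\overline X,P)$ that is $(4\ln(N/p_k)-C)$-separated, has $|P|\geq\phi(N)/2^{k+1}$, and has genus
\begin{equation}\label{genus}
g(N)=1+\frac{\theta(N)\,(N^3-6N^2)}{24\cdot2^k}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{cong}, $m$ is prime to $Q$. Define
\[\Gamma=\{\gamma\in SL_2(\ZZ):\ \gamma\equiv I\ (\mathrm{mod}\ m),\ \ \gamma\equiv\pm I\ (\mathrm{mod}\ p_i)\text{ for each }i\},\]
where the signs are independent. Let $X=\HH/\Gamma$.

\emph{Genus.} The group $\Gamma$ is the preimage of a central subgroup of order $2^k$ in $SL_2(\ZZ/N)$, a group of order $\theta(N)N^3$. Since $m\geq3$, it is torsion free and does not contain $-I$. Its image in $PSL_2(\ZZ)$ is thus normal of index $\iota=\theta(N)N^3/2^{k+1}$. Every cusp has width $N$. So the genus is $1+\iota/12-\iota/(2N)$, which is \eqref{genus}.

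\emph{Traces.} If $\gamma\equiv\varepsilon I\pmod d$ with $\varepsilon=\pm1$, then $d^2$ divides $\det(\gamma-\varepsilon I)=2-\varepsilon\tr\gamma$. That is, $\tr\gamma\equiv2\varepsilon\pmod{d^2}$.

Let $\gamma\in\Gamma$. Then $\tr\gamma=2+m^2s$ for an integer $s$. Let $S$ be the set of indices $i$ with $\gamma\equiv-I\pmod{p_i}$. For $i\notin S$ we have $s\equiv0\pmod{p_i^2}$. For $i\in S$, condition \eqref{cong} gives $m^2s\equiv-4\equiv-m^2Q_i^2\pmod{p_i^2}$. Hence
\[s\equiv-\sum_{i\in S}Q_i^2\pmod{Q^2}.\]
If $S$ is nonempty, then
\[\frac{Q^2}{p_k^2}\leq\sum_{i\in S}Q_i^2=Q^2\sum_{i\in S}\frac1{p_i^2}<\frac{Q^2}2.\]
So in all cases $s=0$ or $|s|\geq Q^2/p_k^2$. A hyperbolic element of $\Gamma$ therefore has $|\tr\gamma|\geq N^2/p_k^2-2$. Its translation length $2\arccosh(|\tr\gamma|/2)$ is at least $4\ln(N/p_k)-C$.

\emph{Cusps.} The translates of $\{y>1\}$ under $SL_2(\ZZ)$ are pairwise disjoint horoballs. They project to cusp neighborhoods of boundary length $N$. The distance between those based at distinct reduced fractions $a/c$ and $a'/c'$ is $2\ln|ac'-a'c|$.

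The set of reduced fractions $a/c$ with $N\mid c$, including $1/0$, is invariant under $\Gamma$. The horoballs at any two of them are at distance at least $2\ln N$. Let $P$ be the set of cusps of $X$ that these fractions represent. Every unit modulo $N$ occurs as a numerator, and the action of $\pm\Gamma$ multiplies the numerator modulo $N$ by one of $2^{k+1}$ fixed units. Hence $|P|\geq\phi(N)/2^{k+1}$.

Finally, apply Lemma \ref{fill} with $w=N/2$. Since $(1-\kappa)\ln N\leq C$, we get $\lsys(\overline X)\geq4\ln(N/p_k)-C$. The points of $P$ are at mutual distance at least $4\ln N-C$.
\end{proof}

Up to bounded errors, these surfaces have $\ln g=3\ln N-k\ln2$ and systole at least $\frac43\ln g+\frac43k\ln2-4\ln p_k$. Take the first $k$ odd primes and a solution $m\leq Q^2+2$ of \eqref{cong}. Then $k\asymp\ln g/\ln\ln g$, so Schmutz Schaller's bound already fails along this sequence.

\section{Reaching every genus}\label{s-every}

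The aim of this section is the following existence theorem.

\begin{theorem}\label{exist}
For every sufficiently large $L$ and every integer
\[g\geq\exp\Big(\frac{3L}4-\frac L{3000\ln L}\Big),\]
there is an $L$-separated pair $(X,P)$ of genus $g$ with $|P|\geq gL^{-6}e^{-L/2}$.
\end{theorem}

Its proof uses two operations that preserve separation. The first adds genera, and the second changes the genus in steps of one.

\begin{lemma}\label{sum}
If $(X_1,P_1)$ and $(X_2,P_2)$ are $L$-separated pairs of genera $g_1$ and $g_2$, then there is an $L$-separated pair $(Y,P)$ of genus $g_1+g_2$ with $|P|=|P_1|+|P_2|-1$.
\end{lemma}

\begin{proof}
Choose $o_i\in P_i$ and a geodesic $\sigma_i:[0,L/2]\to X_i$ starting at $o_i$. Since $\lsys(X_i)\geq L$, we have $\dist(\sigma_i(s),o_i)=s$. Cut $X_i$ along $\sigma_i$. Glue the left side of each slit to the right side of the other, matching parameters.

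The result is a closed oriented surface $Y$ of genus $g_1+g_2$. The two slits form a circle $\Sigma\subset Y$ of length $L$. The metric of $Y$ is hyperbolic except at two cone points of angle $4\pi$. In the induced conformal structure, it has the form $2|d(\zeta^2)|/(1-|\zeta|^4)$ near each of them. Let $P$ be the union of $P_1$ and $P_2$, with $o_1$ and $o_2$ identified. By Lemma \ref{ahlfors} it suffices to prove separation in this singular metric.

Let $c$ be a shortest noncontractible loop in $Y$. It is geodesic away from the cone points. If it misses $\Sigma$, it is a closed geodesic of some $X_i$. If it lies in $\Sigma$, it goes all the way around $\Sigma$. In both cases its length is at least $L$.

Otherwise, each component $\tau$ of $c\setminus\Sigma$ is a geodesic arc in some $X_i\setminus\sigma_i$, with endpoints $\sigma_i(s)$ and $\sigma_i(s')$. Close it up along $\sigma_i$. The resulting loop is not contractible in $X_i$, because geodesics between two points of $\HH$ are unique. Hence
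\[\operatorname{length}(\tau)\geq L-|s-s'|\geq L/2.\]
If there are at least two components, then $c$ has length at least $L$. If there is just one, the rest of $c$ runs in $\Sigma$ and has length at least $|s-s'|$. Again $c$ has length at least $L$.

It remains to check distances in $P$. Points of $P_i\setminus\{o_i\}$ are at distance at least $L/2$ from the slit. So two such points on different sides of $\Sigma$ are at distance at least $L$. For two points of $P_1$, consider the map $Y\to X_1$ that is the natural one on the first side and is
\[x\mapsto\sigma_1\big(\min\{\dist_{X_2}(x,o_2),L/2\}\big)\]
on the second. It is continuous and does not increase lengths. So the two points are at distance at least $L$ in $Y$. The same argument applies to $P_2$.
\end{proof}

\begin{lemma}\label{branch}
Let $(X,P)$ be an $L$-separated pair of genus $g_0$, and let $b$ be an integer with $0\leq2b\leq|P|$. Then there is an $L$-separated pair of genus $2g_0-1+b$ with $|P|$ marked points.
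\end{lemma}

\begin{proof}
Let $Y\to X$ be a connected double cover branched over $2b$ points of $P$. Mark one preimage of each point of $P$. The genus is given by the Riemann-Hurwitz formula. By the Schwarz lemma the covering map does not increase hyperbolic lengths. So the marked points are at mutual distance at least $L$.

A loop in $Y$ of length less than $L$ projects into an open ball of radius $L/2$. This ball is an embedded disc containing at most one branch point. Its preimage is a union of disjoint discs, so the loop is contractible.
\end{proof}

We now show that sums of the genera \eqref{genus} come close to every large integer. The idea is to take third differences over levels with the same prime factors, so that $\theta(N)$ stays constant. This produces differences of genera at every scale.

\begin{proof}[Proof of Theorem \ref{exist}]
Throughout the proof $L$ is large. Put $\rho=L^{-6}e^{-L/2}$. Let $\mathcal S$ be the set of genera $g$ of $L$-separated pairs with $|P|-1\geq\rho g$. By Lemma \ref{sum}, $\mathcal S$ is closed under addition.

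\emph{Step 1: parameters.} Let $k=\lfloor L/(2000\ln L)\rfloor$, and let $p_1,\dots,p_k$ be the first $k$ odd primes. By the prime number theorem $p_k\leq L$. So $q=Q^2$ satisfies
\[9^k\leq q\leq e^{L/1000}.\]
Choose a solution $m_0\in[q,2q)$ of \eqref{cong}. Let $u$ be the least positive integer with $u\equiv1\pmod q$ and
\[N_*:=Qm_0u^{14}\geq L^2e^{L/4}.\]
Since $Qm_0\leq2q^{3/2}$, we have $u^{14}\geq e^{0.2485L}$, and hence $u\geq q^{17}$. The minimality of $u$ then gives $N_*\asymp L^2e^{L/4}$. Put $G=N_*^3/2^k$.

\emph{Step 2: building blocks.} Define $J$ by $2^J\leq u/q<2^{J+1}$, so that $J\leq L$. For $0\leq j\leq J$ and $t\in\{0,1,2,3\}$ put
\[u_{j,t}=u+t2^jq\in[u,4u],\qquad U_j=u_{j,0}u_{j,1}u_{j,2}u_{j,3}.\]
For $\mathbf t=(t_1,\dots,t_{10})\in\{0,1,2,3\}^{10}$ put
\[N_{j,\mathbf t}=Qm_0U_j\prod_{i=1}^{10}u_{j,t_i}\in[N_*,4^{14}N_*].\]
We have $N_{j,\mathbf t}/Q\equiv m_0\pmod q$, so Proposition \ref{block} applies to each of these levels. The resulting pairs are $L$-separated, because $4\ln(N_*/p_k)\geq L+4\ln L$. Their genera satisfy $g(N_{j,\mathbf t})\asymp G$. Since $\phi(N)\geq N/(C\ln N)$, their numbers of marked points satisfy
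\begin{equation}\label{marks}
|P|-1\geq\frac{N_*}{CL2^k}\geq\frac G{CL^5e^{L/2}}\geq3\rho\,g(N_{j,\mathbf t}).
\end{equation}
In particular, all the $g(N_{j,\mathbf t})$ lie in $\mathcal S$. Fix one of these pairs, with genus $g_0$ and $n_0$ marked points.

\emph{Step 3: differences at every scale.} Let $(c_0,c_1,c_2,c_3)=(-1,3,-3,1)$ and $c_{\mathbf t}=\prod_ic_{t_i}$. The sum $\sum_tc_tu_{j,t}^e$ vanishes for $e=0,1,2$, and equals $6(2^jq)^3$ for $e=3$.

Because of the factor $U_j$, the levels $N_{j,\mathbf t}$ with a given $j$ have the same prime factors. So $\theta(N_{j,\mathbf t})=\theta_j$ does not depend on $\mathbf t$. By \eqref{genus},
\[\delta_j:=\sum_{\mathbf t}c_{\mathbf t}\,g(N_{j,\mathbf t})
=\frac{\theta_j(Qm_0U_j)^3\,6^{10}(2^jq)^{30}}{24\cdot2^k}
\asymp G\Big(\frac{2^jq}u\Big)^{30}.\]
Separating the positive and negative terms, we can write $\delta_j=A_j-B_j$ with $A_j,B_j\in\mathcal S$ and $B_j\leq CG$. There is also a universal integer $M$ such that
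\begin{equation}\label{scales}
\delta_{j+1}\leq M\delta_j\quad(0\leq j<J),\qquad g_0\leq M\delta_J.
\end{equation}

Using $N_*^2\leq4q^3u^{28}$ and $u\geq q^{17}$, we find
\[\delta_0\leq C\,\frac{N_*}{2^k}\,\frac{q^{33}}{u^2}\leq\frac{CN_*}{2^kq}.\]
Since $q/L\to\infty$, comparison with \eqref{marks} gives $2\delta_0\leq n_0$. Clearly $\delta_0\leq g_0$ as well. By Lemma \ref{branch} and \eqref{marks},
\begin{equation}\label{fine}
2g_0-1+b\in\mathcal S\qquad\text{for every integer }0\leq b<\delta_0.
\end{equation}

\emph{Step 4: all large integers.} Put $H=M\sum_{j=0}^JB_j$, so that $H\leq CLG$. Let $g\geq H+2g_0-1$. Write
\[g-H-(2g_0-1)=ag_0+x,\qquad a\geq0,\quad0\leq x<g_0.\]
Divide $x$ with remainder by $\delta_J,\delta_{J-1},\dots,\delta_0$ in turn. By \eqref{scales} this gives
\[x=\sum_{j=0}^Je_j\delta_j+b,\qquad0\leq e_j\leq M,\quad0\leq b<\delta_0.\]
Therefore
\[g=ag_0+\sum_{j=0}^J\big(e_jA_j+(M-e_j)B_j\big)+(2g_0-1+b).\]
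All coefficients are nonnegative integers, so $g\in\mathcal S$ by \eqref{fine}. Finally, since $\frac{\ln2}{2000}>\frac1{3000}$,
\[H+2g_0\leq CL^7e^{3L/4}2^{-k}\leq\exp\Big(\frac{3L}4-\frac L{3000\ln L}\Big).\qedhere\]
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{systole} and \ref{closed}}\label{s-proofs}

\begin{proof}[Proof of Theorem \ref{systole}]
For $L=F(g)$ we have
\[\frac{3L}4-\frac L{3000\ln L}=\ln g+\Big(\frac3{8000}-\frac4{9000}+o(1)\Big)\frac{\ln g}{\ln\ln g}.\]
This is less than $\ln g$ when $g$ is large. So Theorem \ref{exist} applies.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{closed}]
The inequalities were proved in Section \ref{s-dist}. For large $g$, apply them to a surface of maximal systole $L$. Since $F(g)\leq L\leq2\ln(4g-2)$, we have $L^2e^{-L/2}=O(g^{-2/3})$. The finitely many remaining genera are absorbed into the constant.
\end{proof}

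\begin{proof}[Proof of Theorem \ref{main}]
The upper bound was proved in Section \ref{s-dist}. For the lower bound, put
\[T=\min\Big\{F(g),\,2\ln\Big(1+\frac g{n+1}\Big)\Big\}.\]
By enlarging $C$ we may assume that $T$ is large. Then $g$ is large too. Let $L=T-13\ln T$.

The function $x\mapsto\frac{3x}4-\frac x{3000\ln x}$ is increasing for large $x$, and $L\leq F(g)$. So the computation in the proof of Theorem \ref{systole} shows that Theorem \ref{exist} applies to $L$ and $g$. Since $g/(n+1)\geq\frac12e^{T/2}$, it gives an $L$-separated pair $(\overline X,P)$ of genus $g$ with
\[|P|\geq gL^{-6}e^{-L/2}\geq\tfrac12(n+1)\,T^{13/2}L^{-6}\geq n+1.\]
Remove $n$ of the points of $P$ to get $X\in\sM_{g,n}$. Apply Proposition \ref{lower} if $n\geq1$, and Theorem \ref{closed} if $n=0$. We obtain
\[\InR(\sM_{g,n})\geq\sqrt{2\pi L}-C\geq\sqrt{2\pi T}-C.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
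(1) For large $g$ and $n\leq g^{1/4}$, the minimum in Theorem \ref{main} is $F(g)$. Squaring gives $\InR(\sM_{g,n})^2\geq2\pi F(g)-O(\sqrt{\ln g})$. The claim follows because $\frac{2\pi}{2000}>\frac1{400}$.

(2) If $g\geq3$ and $n+1\geq g^{1/3}$, then $2\ln(1+g/(n+1))\leq F(g)+2\ln2$. So the two bounds of Theorem \ref{main} differ by $O(1)$. If $g\leq2$, the upper bound alone suffices.
\end{proof}

\end{document}
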